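\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Lov\'asz Local Lemma at a polynomial discount}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Lov\'asz Local Lemma \cite{EL75}, a hypergraph is 2-colourable if, for every edge, the edges $f$ that meet it have total weight $\sum 2^{-|f|}$ at most a small constant. For $k$-SAT the analogous condition is optimal up to a constant factor \cite{GST16}. For $k$-uniform hypergraphs, Radhakrishnan and Srinivasan raised the constant to $\Omega(\sqrt{k/\log k})$ \cite{RS00}. For edges of arbitrary sizes at least $k$, no unbounded improvement appears to be known. Even when the sum is taken over the entire hypergraph, the best published bound is $\Omega(\log k)$ \cite{DGK18}. We prove that, for large $k$, weight $k^{0.18}$ around every edge is allowed, however large the hypergraph and however varied its edge sizes. This follows from a general principle. Suppose that in a CNF no two clauses both share a literal and conflict. Then the lopsided Local Lemma remains valid when the probability $2^{-|C|}$ of violating a clause $C$ is replaced by $O(2^{-|C|}|C|^{-\rho})$, for any fixed $\rho<1/(2\e)$. The proof fixes one variable at a time and uses Shearer's polynomial as a potential.
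\end{abstract}

\section{Introduction}

A \emph{clause} is a finite set of literals over distinct boolean variables. A \emph{formula}, or \emph{CNF}, is a finite family of clauses, with repetitions allowed. It is a $k$-\emph{CNF} if all its clauses have size $k$. We write $\bar L$ for the complement of a literal $L$. Two clauses $C$ and $C'$ \emph{conflict}, written $C\sim C'$, if there is a literal $L\in C$ with $\bar L\in C'$. This relation defines the \emph{conflict graph} of the formula.

We call a formula \emph{coherent} if no two clauses that have a literal in common conflict. Two familiar classes are coherent: \emph{monotone} formulas, in which each clause is entirely positive or entirely negative, and \emph{linear} formulas, in which two clauses share at most one variable. A finite hypergraph $H$ is \emph{2-colourable} if its vertices can be coloured red and blue with no monochromatic edge. Equivalently, the monotone formula $\varphi_H$ that has one positive and one negative clause for each edge is satisfiable. The \emph{weight} of a set of edges $f$ is the sum of the numbers $2^{-|f|}$.

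Erd\H{o}s and Lov\'asz introduced the Local Lemma in order to colour hypergraphs \cite{EL75}. Kratochv\'il, Savick\'y and Tuza deduced from it that $2^k/(\e k)$ occurrences per variable cannot make a $k$-CNF unsatisfiable \cite{KST93}. For a long time the main task was to match this bound by an algorithm. Beck obtained the first algorithm \cite{Bec91}, Moser reached $\Theta(2^{k/2}/k)$ occurrences \cite{Mos08}, and Moser and Tardos closed the gap \cite{MT10}. Gebauer, Szab\'o and Tardos then constructed unsatisfiable $k$-CNFs with $(2/\e+o(1))2^k/k$ occurrences per variable \cite{GST16}. For general formulas, the Local Lemma is therefore the truth up to a constant factor.

Hypergraph colouring behaves differently. Radhakrishnan and Srinivasan showed that, for large $k$, a $k$-uniform hypergraph is 2-colourable if each edge meets at most $0.17\sqrt{k/\ln k}\,2^k$ others \cite{RS00}. Cherkashin and Kozik gave a short proof of a bound of this order \cite{CK15}, and Kozik and Shabanov went further for linear hypergraphs \cite{KS16}. These arguments order or recolour the vertices at a rate tuned to the common edge size.

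Much less is known when the sizes vary. Erd\H{o}s and Lov\'asz conjectured that the total weight of a non-2-colourable hypergraph with all edges of size at least $k$ tends to infinity with $k$. Beck proved this with a bound of order $\log^* k$ \cite{Bec78}. Duraj, Gutowski and Kozik obtained $\Omega(\log k)$ \cite{DGK18}, which is still the best published bound (see \cite{RK26}), and Shabanov obtained $\Omega(\sqrt k)$ for linear hypergraphs \cite{Sha15}. All three results limit the weight of the \emph{whole} hypergraph. Under a \emph{local} hypothesis, which limits only the weight around each edge, we know of no unbounded improvement on the Local Lemma. The local setting is the one for which Czumaj and Scheideler designed their algorithm \cite{CS00}.

Our contribution is a polynomial improvement in this local, non-uniform setting. It holds for all coherent formulas, and each clause receives a discount determined by its own size. The closest earlier work is Shearer's criterion \cite{She85}, its analytic treatment by Scott and Sokal \cite{SS05}, and the lopsided Local Lemma of Erd\H{o}s and Spencer \cite{ES91}. Harvey, Srivastava and Vondr\'ak used Shearer's polynomial to round the variables of a Local Lemma instance one after another \cite{HSV18}, and we follow that outline. The new point is that on the conflict graph of a coherent formula, fixing a variable produces a \emph{surplus} in the polynomial. Shortened clauses lose part of their discount, and we show that at some variable the surplus pays for this loss.

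\section{A discounted Local Lemma}

\begin{theorem}
\label{main}
For every $0<\rho<1/(2\e)$ there is a constant $K$ with the following property. Let $\varphi$ be a coherent formula with nonempty clauses. If there are numbers $x_C\in[0,1)$ such that
\begin{equation}
\label{hyp}
K\,2^{-|C|}\,|C|^{-\rho}\ \le\ x_C\prod_{C'\sim C}(1-x_{C'})\qquad\text{for all } C\in\varphi,
\end{equation}
then $\varphi$ is satisfiable.
\end{theorem}

With $2^{-|C|}$ on the left-hand side, this would be the lopsided Local Lemma.

We first recall Shearer's polynomial. Let $G$ be a loopless graph on a finite set $V$, and let $N[i]$ consist of $i$ and its neighbours. For $p\in[0,\infty)^V$ and $S\subseteq V$ put
\[
Z_S(p)=\sum_{I\subseteq S\text{ independent}}\ \prod_{i\in I}(-p_i).
\]
For $i\in S$ we have
\begin{equation}
\label{rec}
Z_S=Z_{S\setminus\{i\}}-p_i\,Z_{S\setminus N[i]}.
\end{equation}
Call $p$ \emph{admissible} if $Z_S(p)>0$ for all $S\subseteq V$. The following facts are standard or follow directly from standard ones \cite{CF69,She85,SS05}. We include the short proofs.

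\begin{lemma}
\label{facts}
\begin{itemize}
\item[(a)] If $p$ is admissible and $T\subseteq S$, then $Z_S(p)\le Z_T(p)$. Moreover, every $q$ with $0\le q\le p$ is admissible, and
\[
Z_S(p)\le Z_S(q)\exp\Big(-\sum_{i\in S}(p_i-q_i)\Big).
\]
\item[(b)] If $p$ is admissible and $p'$ is not, then $Z_V$ vanishes at the first non-admissible point of the segment from $p$ to $p'$.
\item[(c)] If $x\in[0,1)^V$ and $0\le q_i\le x_i\prod_{j\sim i}(1-x_j)$ for all $i$, then $q$ is admissible and $Z_V(q)\ge\prod_i(1-x_i)$.
\item[(d)] If $p$ and $q$ are admissible and have positive entries, then
\[
\sum_{i\in V}\frac{p_i\,Z_{V\setminus N[i]}(p)}{Z_V(p)}\,\ln\frac{q_i}{p_i}\ \le\ \ln\frac{Z_V(p)}{Z_V(q)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first claim follows from \eqref{rec}. By \eqref{rec} again, lowering one coordinate cannot decrease any $Z_S$, so it preserves admissibility. At every admissible point and for $i\in S$, we have $\partial_i\ln Z_S=-Z_{S\setminus N[i]}/Z_S\le-1$. Integrating from $q$ to $p$ gives the inequality.

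(b) Admissibility is an open condition, so a first non-admissible point exists. By continuity, all $Z_S$ are nonnegative there, and hence one of them is zero. At all earlier points $Z_V\le Z_S$ by (a), so $Z_V$ is zero too.

(c) We show by induction on $|S|$ that $Z_S\ge(1-x_i)Z_{S\setminus\{i\}}>0$ at $q$ for all $i\in S$. Removing the neighbours of $i$ one at a time, the induction hypothesis gives
\[
Z_{S\setminus\{i\}}\ge Z_{S\setminus N[i]}\prod_{j\sim i}(1-x_j).
\]
Thus $q_iZ_{S\setminus N[i]}\le x_iZ_{S\setminus\{i\}}$, and \eqref{rec} completes the induction. The bound on $Z_V$ follows by telescoping.

(d) We claim that for $i\in S$ the ratio $Z_{S\setminus\{i\}}/Z_S$ is a power series in $p$ with nonnegative coefficients which converges at every admissible point. By \eqref{rec}, this ratio equals $1/(1-y)$, where $y=p_iZ_{S\setminus N[i]}/Z_{S\setminus\{i\}}$ lies in $[0,1)$ at admissible points. The quantity $y$ is $p_i$ times a product of such ratios for smaller sets. Expanding $1/(1-y)$ as a geometric series proves the claim by induction on $|S|$.

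By telescoping, $1/Z_V(p)=\sum_\nu c_\nu p^\nu$ with all $c_\nu\ge0$. Choose the multi-index $\nu$ at random with probability $c_\nu p^\nu Z_V(p)$. The series also converges at a multiple of $p$ slightly larger than $p$, so termwise differentiation is allowed and gives $\mathbb E[\nu_i]=p_iZ_{V\setminus N[i]}(p)/Z_V(p)$. By Jensen's inequality,
\[
\frac{Z_V(p)}{Z_V(q)}=\mathbb E\Big[\prod_i(q_i/p_i)^{\nu_i}\Big]\ge\exp\Big(\sum_i\mathbb E[\nu_i]\ln\frac{q_i}{p_i}\Big).\qedhere
\]
\end{proof}

We now define the discounted probabilities. Fix $\rho$ as in Theorem \ref{main}. For an integer $h\ge3$ write
\[
\tau=(2/3)^h,\qquad \eps=2/h,\qquad \eta=\frac{1-\eps}{(1+\eps)\e}.
\]
Choose $h$ so large that
\begin{gather}
2\tau+2\rho/h\le 1/h,\qquad \e\tau\le\eps/(1+\eps),\label{h1}\\
(1+\eps)(2\rho+2h\tau)\le\eta,\qquad (1-\eps)(1-\tau)h/2\ge\eta\ln(2/\tau).\label{h2}
\end{gather}
This is possible because $2\rho<1/\e$ and $\ln(3/2)/\e<1/2$. Put $\pi(j)=1$ for $0\le j\le h$. For $j>h$ put $\pi(j)=\pi(j-1)/s_j$, where
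\[
s_j=\begin{cases}3/2&\text{if } h<j\le2h,\\[2pt] 2+2\rho/j&\text{if } j>2h.\end{cases}
\]
Then $\pi(2h)=\tau$. Since $1+\rho/i\ge(1+1/i)^\rho$, we have for $j\ge2h$
\begin{equation}
\label{decay}
\pi(j)\le\tau\,2^{2h-j}\Big(\frac{2h+1}{j+1}\Big)^{\rho}.
\end{equation}
Hence there is a constant $K$ with $\pi(j)\le K2^{-j}j^{-\rho}$ for all $j\ge1$. This is the constant of the theorem.

Call a formula \emph{good} if the vector $p_C=\pi(|C|)$ is admissible for its conflict graph. By Lemma \ref{facts}(c), condition \eqref{hyp} makes a formula good. Every clause of a good formula has size greater than $h$, because $Z_{\{C\}}=1-p_C$ must be positive.

To \emph{falsify} a literal $L$ means to delete all clauses containing $\bar L$ and to remove $L$ from the remaining clauses. This preserves coherence. We shall prove that in every good coherent formula with at least one clause, some literal over one of its variables can be falsified so that the result is good. The theorem follows by iteration: each step removes a variable and no empty clause ever appears, so eventually all clauses are satisfied.

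Suppose, to the contrary, that $\varphi$ is good and coherent, has $n\ge1$ variables, and that falsifying any of the $2n$ literals over these variables gives a formula that is not good. We keep this assumption for the rest of the section. Let $\varphi_L$ be the set of clauses containing $L$. Each $\varphi_L$ is nonempty, since otherwise falsifying $L$ would leave a subformula of $\varphi$, which is good.

Write
\[
Z=Z_\varphi(p),\qquad D_C=p_C\,Z_{\varphi\setminus N[C]}(p),\qquad s_C=s_{|C|}.
\]
Both $Z$ and the $D_C$ are positive. A clause is \emph{short} if $|C|\le2h$ and \emph{long} otherwise. Set $w_C=\tau/2$ for short clauses and $w_C=p_C$ for long ones. In both cases
\begin{equation}
\label{wbounds}
w_C\le\tau,\qquad w_C\le p_C,\qquad w_C\le(s_C-1)p_C.
\end{equation}
The \emph{load} of a literal is $w(L)=\sum_{C\in\varphi_L}w_C$. For $C\in\varphi_L$ define
\[
D_{C,L}=D_C\int_0^1\e^{-\theta(w(L)-w_C)}\,d\theta .
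\]

The next lemma is where coherence is used. Its exponential factors are the source of the surplus.

\begin{lemma}
\label{onevar}
For every literal $L$,
\[
Z\ \le\ \sum_{C\in\varphi_L}(s_C-1)\,D_{C,L}\ -\sum_{C\in\varphi_{\bar L}}\e^{\,w(\bar L)-w_C}\,D_{C,\bar L}.
\]
\end{lemma}

\begin{proof}
Let $P=\varphi_L$ and $Q=\varphi_{\bar L}$, and let $R$ consist of the remaining clauses. Every clause of $P$ conflicts with every clause of $Q$, so no independent set meets both. Therefore
\begin{equation}
\label{split}
Z=Z_{R\cup P}(p)-\big(Z_R(p)-Z_{R\cup Q}(p)\big).
\end{equation}
Write $S_C=\varphi\setminus N[C]$. For $C\in P$ we have $S_C=(R\cup P)\setminus N[C]$, and by coherence $S_C$ contains $P\setminus\{C\}$. The same holds with $Q$ in place of $P$.

Falsifying $L$ gives a formula whose conflict graph is the one induced on $R\cup P$. Its vector $p'$ is obtained from $p$ by multiplying $p_C$ by $s_C$ for each $C\in P$. By assumption $p'$ is not admissible. Let $p^\theta=p+\theta(p'-p)$, a vector on $R\cup P$. By Lemma \ref{facts}(b) there is $\theta^*\in(0,1]$ such that $Z_{R\cup P}(p^{\theta^*})=0$ and $p^\theta$ is admissible for $0\le\theta<\theta^*$. Hence
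\[
Z_{R\cup P}(p)=\int_0^{\theta^*}\sum_{C\in P}(s_C-1)\,p_C\,Z_{S_C}(p^\theta)\,d\theta.
\]
For $\theta<\theta^*$ and $C\in P$, Lemma \ref{facts}(a) and \eqref{wbounds} give
\[
Z_{S_C}(p^\theta)\le Z_{S_C}(p)\exp\Big(-\theta\sum_{C'\in P\setminus\{C\}}(s_{C'}-1)p_{C'}\Big)\le Z_{S_C}(p)\,\e^{-\theta(w(L)-w_C)}.
\]
It follows that
\[
Z_{R\cup P}(p)\le\sum_{C\in P}(s_C-1)D_{C,L}.
\]

Next let $\tilde p^{\,\theta}$ be obtained from $p$ by multiplying the entries in $Q$ by $1-\theta$. For $C\in Q$, Lemma \ref{facts}(a) and \eqref{wbounds} give $Z_{S_C}(\tilde p^{\,\theta})\ge Z_{S_C}(p)\,\e^{\theta(w(\bar L)-w_C)}$. Using $\int_0^1\e^{\theta t}\,d\theta=\e^{t}\int_0^1\e^{-\theta t}\,d\theta$, we obtain
\[
Z_R(p)-Z_{R\cup Q}(p)=\int_0^1\sum_{C\in Q}p_C\,Z_{S_C}(\tilde p^{\,\theta})\,d\theta
\ \ge\ \sum_{C\in Q}\e^{\,w(\bar L)-w_C}D_{C,\bar L}.
\]
Substituting both estimates into \eqref{split} proves the lemma.
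\end{proof}

A first consequence is that all loads are small.

\begin{lemma}
\label{loads}
For every literal $L$ we have $w(L)+w(\bar L)\le1/h$.
\end{lemma}

\begin{proof}
Let $X=\sum_{C\in\varphi_L}D_{C,L}$ and $Y=\sum_{C\in\varphi_{\bar L}}D_{C,\bar L}$, both of which are positive. Every clause has $s_C-1\le\e^{\rho/h}$ and $w_C\le\tau$. Since $Z>0$, Lemma \ref{onevar} applied to $L$ and to $\bar L$ gives
\[
\e^{\,w(\bar L)-\tau}\,Y<\e^{\rho/h}X\qquad\text{and}\qquad \e^{\,w(L)-\tau}X<\e^{\rho/h}\,Y.
\]
Multiplying these yields $w(L)+w(\bar L)<2\tau+2\rho/h$. Now apply \eqref{h1}.
\end{proof}

Let $W_C=\sum_{C'\sim C}w_{C'}$ be the weight in conflict with $C$, and define
\[
\Sigma=\sum_{C\in\varphi}\frac{D_C}{Z}\left(\eta\Big(1+\ln\frac{w_C}{p_C}\Big)-(1-\eps)\,W_C\right).
\]
We bound $\Sigma$ in two incompatible ways. The first bound says that, since no variable can be fixed, the conflicts must be light.

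\begin{lemma}
\label{lower}
$\Sigma\ge2n$.
\end{lemma}

\begin{proof}
For each literal $L$, multiply the inequality of Lemma \ref{onevar} by
\[
\mu_L=\e^{(w(L)-w(\bar L))/2},
\]
and add up the $2n$ resulting inequalities. Since $\mu_L+\mu_{\bar L}=\mu_L+1/\mu_L\ge2$, the left-hand side is at least $2nZ$. On the right-hand side, the coefficient of $D_{C,L}$ is
\begin{align*}
\mu_L(s_C-1)-\mu_{\bar L}\,\e^{\,w(L)-w_C}
&=\mu_L\big(s_C-1-\e^{\,w(\bar L)-w_C}\big)\\
&\le\mu_L\big(s_C-2+w_C-w(\bar L)\big).
\end{align*}
Put $m_{C,L}=\mu_LD_{C,L}/D_C$. By Lemma \ref{loads},
\[
1-\eps\le\e^{-3/(2h)}\le m_{C,L}\le\e^{1/(2h)}\le1+\eps.
\]
Also $\sum_{L\in C}w(\bar L)\ge W_C$. Therefore
\[
2nZ\le\sum_{C\in\varphi}D_C\big(a_C-(1-\eps)W_C\big),\qquad\text{where } a_C=(s_C-2+w_C)\sum_{L\in C}m_{C,L}.
\]
It remains to check that $a_C\le\eta\,(1+\ln(w_C/p_C))$ for every clause.

If $C$ is long, then $w_C=p_C$, and \eqref{decay} gives $|C|\,p_C\le2h\tau$. By \eqref{h2},
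\[
a_C\le(1+\eps)\big(2\rho+|C|\,p_C\big)\le(1+\eps)(2\rho+2h\tau)\le\eta.
\]
If $C$ is short, then $s_C-2+w_C=-(1-\tau)/2$, $|C|>h$ and $w_C/p_C\ge\tau/2$. By \eqref{h2},
\[
a_C\le-(1-\eps)(1-\tau)h/2\le\eta\ln(\tau/2)\le\eta\ln(w_C/p_C).\qedhere
\]
\end{proof}

The second bound comes from the ordinary Local Lemma condition, which prevents the conflicts from being that light.

\begin{lemma}
\label{upper}
$\Sigma\le n/h^2$.
\end{lemma}

\begin{proof}
Put $y_C=\e\,w_C$ and $q_C=y_C\prod_{C'\sim C}(1-y_{C'})$. By \eqref{wbounds} and \eqref{h1} we have $0<y_C\le\eps/(1+\eps)$. Hence
\[
-\ln(1-y_C)\le\frac{y_C}{1-y_C}\le(1+\eps)\,\e\,w_C,
\]
and consequently
\[
\eta\ln\frac{q_C}{p_C}\ \ge\ \eta\Big(1+\ln\frac{w_C}{p_C}\Big)-(1-\eps)W_C.
\]
By Lemma \ref{facts}(c), $q$ is admissible and $Z_\varphi(q)\ge\prod_C(1-y_C)$. By Lemma \ref{facts}(a), $Z\le Z_\emptyset=1$. Lemma \ref{facts}(d) now gives
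\[
\Sigma\le\eta\sum_C\frac{D_C}{Z}\ln\frac{q_C}{p_C}\le\eta\ln\frac{Z}{Z_\varphi(q)}\le-\eta\sum_C\ln(1-y_C)\le\sum_Cw_C.
\]
Every clause has more than $h$ literals. By Lemma \ref{loads}, we conclude that $\sum_Cw_C\le\frac1h\sum_Lw(L)\le n/h^2$.
\end{proof}

Lemmas \ref{lower} and \ref{upper} contradict each other. Some literal can therefore always be falsified while keeping the formula good, and Theorem \ref{main} is proved. \qed

\section{Colourings and bounded occurrences}

We now derive the result announced in the abstract. It places no restriction on the number of vertices or edges, on the largest edge size, or on the way edges overlap.

\begin{theorem}
\label{colour}
For every $0<\rho<1/(2\e)$ there is $c>0$ such that a hypergraph $H$ with nonempty edges is 2-colourable whenever
\[
\sum_{f\in H:\ f\cap g\neq\emptyset}2^{-|f|}\,|f|^{-\rho}\ \le\ c\qquad\text{for every edge } g\in H.
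\]
In particular, for all sufficiently large $k$, a hypergraph whose edges have size at least $k$ is 2-colourable if the edges meeting any one edge have weight at most $k^{0.18}$.
\end{theorem}

\begin{proof}
Take $K$ from Theorem \ref{main} and let $c=1/(4K)$. The formula $\varphi_H$ is coherent. A clause coming from $g$ conflicts exactly with the clauses of the opposite sign that come from edges meeting $g$, including $g$ itself. Set $x_C=2K\,2^{-|C|}|C|^{-\rho}$. Then $x_C\le1/2$ and $\sum_{C'\sim C}x_{C'}\le1/2$. Thus $\prod_{C'\sim C}(1-x_{C'})\ge1/2$, which gives \eqref{hyp}.

For the last statement, note that $1/(2\e)=0.1839\ldots$ and take $\rho=0.183$. The sum in the hypothesis is then at most $k^{-0.003}$, which is less than $c$ for large $k$.
\end{proof}

There is also a version in terms of occurrences, the parameter studied in \cite{KST93,Mos08}.

\begin{theorem}
\label{occ}
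For every $0<\rho<1/(2\e)$ there is $c>0$ such that the following holds for all $k\ge1$. A coherent formula whose clauses have size at least $k$ is satisfiable whenever
\[
\sum_{C\ni L}2^{-|C|}\,\e^{|C|/k}\ \le\ c\,k^{\rho-1}\qquad\text{for every literal } L.
\]
In particular, for all sufficiently large $k$, every coherent $k$-CNF in which each variable occurs at most $2^k/k^{0.82}$ times is satisfiable.
\end{theorem}

\begin{proof}
Let $c=1/(2K)$ and $x_C=K\,2^{-|C|}k^{-\rho}\e^{|C|/k}$. The values $x_C$ of the clauses containing any one literal sum to at most $1/(2k)$. Since $1-x\ge\e^{-2x}$ for $0\le x\le1/2$, we get $\prod_{C'\sim C}(1-x_{C'})\ge\e^{-|C|/k}$. As $k^{-\rho}\ge|C|^{-\rho}$, condition \eqref{hyp} holds. The last statement again follows with $\rho=0.183$.
\end{proof}

Coherence cannot be dropped. For large $k$, each clause in the unsatisfiable $k$-CNFs of \cite{GST16} conflicts with at most $2^k$ others. With $x_C=2^{-k-1}$, the right-hand side of \eqref{hyp} is then at least $2^{-k}/4$. For general formulas, no discount that grows without bound is therefore possible.

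Nor can the discount be more than polynomial. Erd\H{o}s showed that there are non-2-colourable $k$-uniform hypergraphs of total weight $O(k^2)$ \cite{Erd64}, so Theorems \ref{main} and \ref{colour} fail for every $\rho>2$.

\section{Conclusion}

For hypergraph 2-colouring with arbitrary edge sizes, and more generally for coherent formulas, the Local Lemma can be improved by a polynomial factor under a purely local hypothesis. The largest possible improvement is also polynomial.

Two limitations remain. The first is the exponent. For uniform hypergraphs our bound is weaker than the one of \cite{RS00}, and we do not know whether the exponent $1/2$ can be reached when the sizes vary. Our constant is the product of two factors: the surplus of Lemma \ref{onevar} contributes $1/2$, and the threshold of the Local Lemma in Lemma \ref{upper} contributes $1/\e$. The surplus rests on the crude estimate $Z_{S\setminus N[i]}\ge Z_S$, which seems the natural place to look for more.

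The second is that the proof gives no efficient algorithm. To choose the next literal, it has to test admissibility arbitrarily close to the boundary of Shearer's region. The question of search versus existence raised in \cite{Mos08}, which \cite{MT10} answered for the classical lemma, thus returns for the discounted one: can the colourings of Theorem \ref{colour} be found in polynomial time?

\end{document}
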